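# The reformulated Baum–Connes conjecture holds for groups that violate the classical one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimal exact correspondence crossed product of every locally compact group, answering a question of Buss, Echterhoff and Willett. We then prove the Baum–Guentner–Willett reformulation of the Baum–Connes conjecture, with arbitrary coefficients, for sparse graphical small cancellation groups and their semidirect products with amenable groups. These include groups containing expanders, and groups for which the classical conjecture fails without coefficients.

## 1. Introduction

Every crossed product $\rtimes_\mu$ between the maximal and reduced ones has an assembly map
$$\mathrm{as}_\mu:K^{\rm top}_*(G;A)\to K_*(A\rtimes_{\max}G)\to K_*(A\rtimes_\mu G).$$
The classical Baum–Connes conjecture says that $\mathrm{as}_r$ is bijective. It fails with coefficients for groups containing expanders [HLS, Os]. OpenAI recently showed that it also fails for $A=\mathbb C$, both in surjectivity [O1] and in injectivity [O2].

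Baum, Guentner and Willett [BGW] proposed replacing $\rtimes_r$ by the minimal exact Morita compatible crossed product $\rtimes_{\mathcal E}$. We say that $G$ *satisfies BGW* if $\mathrm{as}_{\mathcal E}$ is bijective for all separable $A$. Buss, Echterhoff and Willett showed that, for separable systems, $\rtimes_{\mathcal E}$ is the minimal exact correspondence functor, and that it descends to $KK$-theory [BEW1, §§6, 8]. We also write $\rtimes_{\mathcal E}$ for that correspondence functor on nonseparable algebras.

**Previous results.**

- BGW holds for a-T-menable groups [HK, BGW] and hyperbolic groups [La]. These groups also satisfy the classical conjecture.
- For certain groups containing expanders, $\mathrm{as}_{\mathcal E}$ is bijective for particular coefficient algebras built from the expander [WY, BGW].
- Alekseev and Finn-Sell [AF] prove that $\mathrm{as}_r$ is injective for lacunary hyperbolic groups. They prove surjectivity for $A=\mathbb C$ under rapid decay and a sparsity hypothesis.

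To my knowledge, no group violating the classical conjecture was known to satisfy BGW, and $\rtimes_{\mathcal E}$ had not been identified for non-exact groups. A description implying $C^*_{\mathcal E}(G)=C^*_r(G)$ was asserted in [BEW2], but that paper has gaps, recorded in its erratum.

**New results.** Let $C_{ub}(G)$ be the algebra of bounded continuous functions on which left translation is norm continuous. The first theorem answers [BEW1, Question 9.4].

**Theorem A.** *For every locally compact group $G$ and $G$-algebra $A$, the algebra $A\rtimes_{\mathcal E}G$ is the closure of $C_c(G,A)$ in $(A\otimes C_{ub}(G))\rtimes_{\max}G$.*

Let $S$ be a finite set and $F$ the free group on $S$. Let $\Theta_1,\Theta_2,\dots$ be finite connected graphs with reduced $S$-labellings and girths $100<\sigma_n<\infty$. We use the following small cancellation condition.

**(SC)** A reduced word of length at least $\sigma_n/100$ that labels a path in $\Theta_n$ labels no other path in $\bigsqcup_m\Theta_m$.

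The family *defines* the quotient of $F$ by the labels of its closed paths. For an infinite family, (SC) forces $\sigma_n\to\infty$.

**Theorem B.** *To each finite family satisfying (SC) one can assign a number $f(\Theta_1,\dots,\Theta_k)$ with the following property. Suppose that $(\Theta_n)$ satisfies (SC) and is **sparse**, meaning that*
$$\min_{n>k}\sigma_n\ge f(\Theta_1,\dots,\Theta_k)\quad\text{for infinitely many }k.$$
*Then the group $G$ it defines satisfies BGW. So does every subgroup of every semidirect product $V\rtimes G$ with $V$ countable and amenable.*

Every infinite family satisfying (SC) has a sparse subsequence. This gives the examples for which the reformulation was designed.

**Corollary C.**

1. *There is a finitely generated group that contains an isometrically embedded expander and satisfies BGW. The classical conjecture with coefficients fails for it.*
2. *The group $H$ of [O1], for which $C^*_r(H)$ contains a projection of irrational trace, can be chosen to satisfy BGW. Then $K_0(C^*_{\mathcal E}(H))\to K_0(C^*_r(H))$ is not surjective. In particular, $C^*_{\mathcal E}(H)\ne C^*_r(H)$.*

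Theorem A also identifies the injectivity half of BGW with the maximal strong Novikov conjecture with coefficients.

**Corollary D.** *For a countable group, $\mathrm{as}_{\mathcal E}$ is injective for all separable coefficients if and only if $\mathrm{as}_{\max}$ is.*

Sparsity is needed in our proof of Theorem B, and BGW for general groups is not settled here.

**Method.** As in [AF], we transfer Lafforgue's theorem from hyperbolic approximations $\Gamma$ to their limit $G$. The reduced norm of $\Gamma$ cannot suffice for this, because the classical conjecture fails for $G$. We enlarge it by allowing arbitrary representations along the trees in $\Gamma$ that cover the remaining relators. The larger norm controls $\rtimes_{\mathcal E}$ for $G$ (Sections 3 and 5). The main step, Theorem 4.1, is that enlarging the norm does not change $K$-theory, even if $\Gamma$ has property (T).

We use four known facts about countable groups and separable coefficients.

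- **(K1)** The map $\mathrm{as}_r$ is bijective for amenable groups [HK] and hyperbolic groups [La].
- **(K2)** The map $\mathrm{as}_{\max}$ is natural for group homomorphisms. If $G=\varinjlim G_k$ and $A$ is a $G$-algebra, then $K_*^{\rm top}(G;A)=\varinjlim K_*^{\rm top}(G_k;A)$ [BEL, Kr].
- **(K3)** Call $N$ *negligible* if $K_*(N\rtimes L)=0$ for all finite $L\le G$. Then $K^{\rm top}_*(G;N)=0$. Every $A$ lies in an exact triangle $P\to A\to N$ in $KK^G$, with $N$ negligible and $P$ in the localizing subcategory generated by algebras induced from finite subgroups [MN].
- **(K4)** For $H\le G$, one has $K^{\rm top}_*(G;\operatorname{Ind}_H^GA)\cong K^{\rm top}_*(H;A)$ [CE].

## 2. The minimal exact correspondence functor

### Proof of Theorem A

Put $C=C_{ub}(G)$. The completion in the theorem is an exact correspondence functor [BEW1, §9.1]. Let $\rtimes_\mu$ be any exact correspondence functor, and let $(\pi\times\rho,u)$ be a nondegenerate covariant representation of $A\otimes C$ on $\mathcal H$. We must show that $\pi\rtimes u$ is continuous for the $\mu$-norm.

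Let $M=\rho(C)''$, with the action $\operatorname{Ad}u$, and let $M_c$ be its norm-continuous part. Let $L^2(M)$ be the standard form of this abelian algebra, and $v$ the canonical implementation of the action [Ha]. For $\nu,\nu'\in M_*^+$ and $c\in M_+$,
$$v_g\nu^{1/2}=(g\nu)^{1/2},\qquad (c\nu)^{1/2}=c^{1/2}\nu^{1/2},\qquad \|\nu^{1/2}-\nu'^{1/2}\|^2\le\|\nu-\nu'\|. \tag{2.1}$$

**Step 1. The representation $\rho\rtimes v$ factors through $C\rtimes_rG$.**

Write $k*{}$ for the integrated action of $k\in L^1(G)$. Let $(k_i)$ be an approximate identity of probability densities with shrinking supports. For $\nu\in M_*$ and $\psi\in L^\infty(G)$, put
$$\tilde\nu(\psi)=\lim_i\nu(\rho(k_i*\psi)).$$
If $\nu=k*\nu'$, the limit is $\nu'(\rho(k^\sharp*\psi))$, where $k^\sharp(g)=\Delta(g)^{-1}k(g^{-1})$. Such $\nu$ are dense, so the limit always exists and is independent of $(k_i)$.

It follows that $\nu\mapsto\tilde\nu$ is a positive contraction commuting with $G$ and $L^1(G)$, and that $\tilde\nu|_C=\nu\circ\rho$. It is also $C$-linear, because $\|k_i*(c\psi)-c(k_i*\psi)\|\to0$ for $c\in C$.

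Fix a normal state $\nu$, a compact set $K\subset G$ and $0<\varepsilon<1$. Choose:

- a probability density $k$ with $\|k*\nu-\nu\|<\varepsilon$;
- a neighbourhood $U$ of $1$ with $\|gk-k\|_1<\varepsilon$ for $g\in U$;
- elements $g_0=1,g_1,\dots,g_n$ with $K\subset\bigcup g_jU$.

Write $\bar\nu=\frac1{n+1}\sum_j g_j\nu$. By the Radon–Nikodym and Kaplansky theorems, there are $c_j\in C_+$ such that
$$\|k*\nu-\nu\|<\varepsilon,\qquad \|g_j\nu-c_j\bar\nu\|<\varepsilon\quad(0\le j\le n). \tag{2.2}$$

The state $\tilde\nu\in L^1(G)^{**}$ satisfies the same inequalities. It is therefore a weak\* limit of probability densities $\phi$ satisfying (2.2), by Day's convexity argument. Indeed, (2.2) has the form $\|L\phi\|<\varepsilon$ for one bounded operator $L$ on $L^1(G)$. If it failed for all densities in a convex weak\* neighbourhood of $\tilde\nu$, Hahn–Banach separation would give $\|L^{**}\tilde\nu\|\ge\varepsilon$.

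For such $\phi$ and $g\in g_jU$, we have $\|g\phi-c_j\bar\phi\|\le4\varepsilon$. By (2.1), applied to $L^\infty(G)$,
$$\big|\langle c\lambda_g\phi^{1/2},\phi^{1/2}\rangle-\bar\phi(c\sqrt{c_jc_0})\big|\le5\sqrt\varepsilon\,\|c\|\qquad(c\in C).$$
The same estimate holds with $(\nu,v)$ in place of $(\phi,\lambda)$. Moreover, $\bar\phi\to\bar\nu\circ\rho$ uniformly on compact subsets of $C$.

So the vector state of $\nu^{1/2}$ on $C_c(G,C)$ is a pointwise limit of vector states of the representation on $L^2(G)$. That is the regular representation induced from evaluation at $1$. The vectors $\nu^{1/2}$ span $L^2(M)$, which proves Step 1.

**Step 2. The representation $\mathrm{id}\rtimes v$ factors through $M_c\rtimes_\mu G$.**

We use a device from [BEW2, §3]. Consider bounded nets $(c_i)$ in $C$, indexed by the strong\* neighbourhoods of $0$ in $M$, such that $\rho(c_i)$ converges strong\* on $L^2(M)$. Let $E$ be the norm-continuous part of the algebra of these nets. Let $q:E\to M_c$ be the limit map.

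By Kaplansky's theorem, each $m\in M_c$ is the limit of some such net. For $k\in C_c(G)$, the net $(k*c_i)$ lies in $E$ and has limit $k*m$, since bounded strong convergence is uniform on compact sets of vectors. Thus $q$ has dense range and is surjective.

For $b=(b_i)\in C_c(G,E)$, the operators $(\rho\rtimes v)(b_i)$ converge strongly to $(\mathrm{id}\rtimes v)(q\circ b)$. By Step 1, this limit has norm at most $\|b\|_r\le\|b\|_\mu$. We obtain a representation of $E\rtimes_\mu G$ vanishing on $\ker q\rtimes_\mu G$. By exactness, it factors through $M_c\rtimes_\mu G$.

**Step 3. Induction.**

Let $X$ consist of the bounded $M$-linear maps $x:L^2(M)\to\mathcal H$ for which $g\mapsto u_gxv_g^*$ is norm continuous. Since $M$ is maximal abelian on $L^2(M)$, we have $x^*y\in M_c$ for $x,y\in X$. With the left action $\pi$, this makes $X$ an equivariant $A$–$M_c$ correspondence.

Every vector of $\mathcal H$ lies in the range of an $M$-linear partial isometry from $L^2(M)$. Smoothing this operator over $G$ approximates it strongly by elements of $X$. Hence $x\otimes\xi\mapsto x\xi$ identifies $X\otimes_{M_c}L^2(M)$ with $\mathcal H$.

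Thus $\pi\rtimes u$ is induced from the representation in Step 2 through $X\rtimes_\mu G$. Since $\rtimes_\mu$ is a correspondence functor, $\pi\rtimes u$ is $\mu$-continuous. ∎

### Consequences for discrete groups

From now on, groups are countable and discrete. For a unital commutative $G$-algebra $C$, let $\|\cdot\|_C$ be the norm on $A\rtimes_{\rm alg}G$ inherited from $(A\otimes C)\rtimes_{\max}G$. An equivariant unital completely positive map $C_1\to C_2$ descends to maximal crossed products and fixes $A\rtimes_{\rm alg}G$. It therefore gives
$$\|\cdot\|_{C_2}\le\|\cdot\|_{C_1}. \tag{2.3}$$

**Lemma 2.1.** *If $G$ satisfies BGW, then so do its subgroups, and so does $V\rtimes G$ for $V$ amenable.*

*Proof.* The functor $\rtimes_{\mathcal E}$ is exact, commutes with direct sums and descends to $KK$-theory. On algebras induced from finite subgroups it equals $\rtimes_r$. By (K3), BGW is therefore equivalent to the vanishing of $K_*(N\rtimes_{\mathcal E}G)$ for all negligible $N$.

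Let $H\le G$, and let $N$ be a negligible $H$-algebra. There are $H$-equivariant unital homomorphisms in both directions between $\ell^\infty(H)$ and $\ell^\infty(G)$. By Theorem A, (2.3) and Green's imprimitivity theorem, $N\rtimes_{\mathcal E}H$ is a full corner of $(\operatorname{Ind}_H^GN)\rtimes_{\mathcal E}G$. Its $K$-theory vanishes by (K4) and BGW for $G$.

Now let $N$ be a negligible $V\rtimes G$-algebra. By (K1) for $V\rtimes L$, with $L\le G$ finite, the $G$-algebra $N\rtimes V$ is negligible. An invariant mean on $V$ gives an equivariant conditional expectation $\ell^\infty(V\rtimes G)\to\ell^\infty(G)$. Theorem A and (2.3) then give
$$N\rtimes_{\mathcal E}(V\rtimes G)=(N\rtimes V)\rtimes_{\mathcal E}G,$$
whose $K$-theory vanishes. ∎

*Proof of Corollary D.* Injectivity of $\mathrm{as}_{\mathcal E}$ implies that of $\mathrm{as}_{\max}$. For the converse we use an idea of Higson [Hi].

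Let $Y$ be the state space of $\ell^\infty(G)$. Apply (2.3) to the evaluation map $\ell^\infty(G)\to C(Y)$. By Theorem A, this gives a homomorphism
$$A\rtimes_{\mathcal E}G\to(A\otimes C(Y))\rtimes_{\max}G.$$
The target is the direct limit of the corresponding algebras for the state spaces $Y'$ of separable invariant unital subalgebras of $\ell^\infty(G)$.

If $\mathrm{as}_{\mathcal E}(z)=0$, maximal injectivity therefore shows that $z$ vanishes in some $K_*^{\rm top}(G;A\otimes C(Y'))$. The convex set $Y'$ is equivariantly contractible for each finite subgroup. So the cone of $A\to A\otimes C(Y')$ is negligible, and $z=0$. ∎

## 3. Trees in small cancellation groups

For a family satisfying (SC), call the image of a label-preserving map from some $\Theta_n$ to the Cayley graph a *relator*. Write $\sigma(P)$ for the girth of a relator $P$. We use three standard facts.

- These maps are isometric embeddings with convex images [GS, Lemma 2.15]. By (SC), distinct relators $P,P'$ share no reduced path of length at least $\min(\sigma(P),\sigma(P'))/100$.
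- Every closed path bounds a van Kampen diagram whose faces are simple cycles in relators and whose interior arcs are pieces [Gr]. Thus an interior arc of a face $\Pi$ has length less than $\sigma(\Pi)/100$, where $\sigma(\Pi)\le|\partial\Pi|$ is the girth of its relator. All diagrams below have this form.
- A finite family defines a hyperbolic group [Gr].

A *polygon* will be a closed path with at most four sides, each a geodesic or a single edge.

**Lemma 3.1.** *Let $\Pi$ be a face in a diagram for a polygon.*

1. *The edges of $\Pi$ on any one side lie in a subpath of that side which is contained in the relator of $\Pi$ and has length at most $|\partial\Pi|/2$.*
2. *The face $\Pi$ has fewer than $\sigma(\Pi)/8$ interior edges.*

*Proof.* Part 1 follows from convexity.

For part 2, pass to the disc component containing $\Pi$. Its boundary is again a polygon, and we may assume it has more than one face. Let $e$ and $i$ count the exterior and interior arcs of a face. Euler's formula gives
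$$\sum_{\rm faces}(6-2e-i)\ge6.$$
A face with $e\ge2$ has $i\ge2$. A face with $e=0$, or with a single exterior arc contained in one side, has $i\ge50$. These faces contribute at most $0$. The remaining faces contain corners. There are at most four of them, and each contributes at most $3$. Hence every summand is at least $-6$, so $i\le12$. ∎

Fix $\Theta_1,\dots,\Theta_k$, and let $\Gamma$ be the hyperbolic group they define. Let $c$ be the largest of their diameters. Write $\bar w\in\Gamma$ for the image of $w\in F$.

A reduced word is *thin* if, for each $n\le k$, it has no subword of length at least $\sigma_n/100$ labelling a path in $\Theta_n$. A path is thin if its label is. If further graphs are added subject to (SC), all their reduced paths are thin.

**Lemma 3.2.** *A thin path in $\Gamma$ is the unique geodesic between its endpoints. The label of a triangle with thin sides is trivial in $F$.*

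*Proof.* Induct on the length of the path. The path without its last edge, that edge, and a geodesic between the endpoints form a triangle. By Lemma 3.1, a face in its diagram would satisfy
$$|\partial\Pi|<\sigma(\Pi)/100+1+|\partial\Pi|/2+\sigma(\Pi)/8,$$
which is impossible. So the two reduced labels agree. The same count excludes faces for a triangle with thin sides. ∎

Let $\Omega$ be the set of nonempty $T\subset\Gamma$ such that any two points $v,v'\in T$ are joined by a thin path inside $T$. Write $w(v,v')\in F$ for its label. By Lemma 3.2, $T$ is a convex subtree, and
$$w(v,v')w(v',v'')=w(v,v'').$$
The set $\Omega\cup\{\emptyset\}$ is closed in $2^\Gamma$, so $\Omega$ is a locally compact $\Gamma$-space. It contains the singletons.

Enumerate $\Gamma$ in order of nondecreasing length. Let $p_Tx$ be the point $v\in T$ for which $x^{-1}v$ comes first. This is a nearest-point projection. It is locally constant in $T$ and satisfies $p_{gT}(gx)=g\,p_Tx$.

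**Lemma 3.3.** *There is an integer $\kappa\ge1$ such that the following hold for all $T\in\Omega$ and $x,y\in\Gamma$.*

1. $d(p_Tx,p_Ty)\le d(x,y)+2\kappa$.
2. *Let $v\in[p_Tx,p_Ty]$ satisfy $d(v,p_Tx)\ge\kappa$. If $d(v,p_Ty)\ge\kappa$ or $y\in T$, then $d(x,y)=d(x,v)+d(v,y)$.*

*Proof.* Hyperbolicity and convexity give an integer $\kappa_0$ with this property: if $d(p_Tx,p_Ty)\ge\kappa_0$, then a geodesic $[x,y]$ contains points $x',y'$ within $\kappa_0$ of $p_Tx,p_Ty$. Put $\kappa=\kappa_0+c+2$. Part 1 follows.

For part 2, take $y'=y$ if $y\in T$. Consider the quadrilateral formed by $[p_Tx,p_Ty]$, $[x',y']$ and two short sides. The count in Lemma 3.2 shows that every face has an edge on a short side. So an edge of $[p_Tx,p_Ty]$ at $v$ lies in no face and on no short side. The boundary of the diagram traverses this edge twice. The second traversal must be on $[x',y']$, and hence $v\in[x,y]$. ∎

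The next proposition says that later relators destroy exactness only along these trees.

**Proposition 3.4.** *For each $\varepsilon>0$ there is $\sigma$ with the following property. Let $G$ be defined by a family extending $\Theta_1,\dots,\Theta_k$, satisfying (SC), with $\sigma_n\ge\sigma$ for $n>k$. Then there are finitely supported probability measures $\zeta_x$ on $\Omega$, for $x\in G$, all supported in one compact set, such that*
$$\|\zeta_x-s\zeta_{xs}\|_1\le\varepsilon\qquad(x\in G,\ s\in S^{\pm1}).$$

*Proof.* Hyperbolic groups are bi-exact [BO, §§5.3, 15.1]. That is, there is a map $\theta:\Gamma\to\operatorname{Prob}(\Gamma)$ with $\|\theta(ayb)-a\theta(y)\|_1\to0$ as $y\to\infty$, for all $a,b\in\Gamma$. Choose an integer $L>\max(2c+3,4/\varepsilon)$ such that
$$\|\theta(y)-s\theta(y')\|_1<\varepsilon/2\quad\text{if }|y|=|y'|=L,\ s\in S^{\pm1},\ d(y,sy')\le2c+1. \tag{3.1}$$
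After a small perturbation, the finitely many measures in (3.1) have finite support. Regard them as measures on singletons in $\Omega$. Put $\sigma=1000L$.

Work in the Cayley graph of $G$. Call a relator or face *large* if it comes from $\Theta_n$ with $n>k$, and *small* otherwise. Lemma 3.1 has two consequences.

**(a)** A polygon of perimeter less than $\sigma/2$ has no large faces. Its label is therefore trivial in $\Gamma$.

**(b)** Consider a triangle formed by geodesics $\gamma,\gamma'$ ending at $1$ and a third side of length at most $\sigma/100$. If a face $\Pi$ is large, or has no edge on the third side, then it has more than $\sigma(\Pi)/3$ edges on each of $\gamma$ and $\gamma'$.

For a large relator $P$, let $Z_P$ be the set of points from which some geodesic to $1$ begins with a subpath in $P$ of length at least $\sigma(P)/3$.

*Claim. If $P\ne P'$, then $d(Z_P,Z_{P'})>\sigma/100$.*

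Suppose that $z\in Z_P$ and $z'\in Z_{P'}$ are at distance $\ell\le\sigma/100$. Assume $m=\sigma(P)\le\sigma(P')$. Let $\gamma,\gamma'$ be the corresponding geodesics, and fill the triangle they form with $[z,z']$. Let $\tau$ be the part of $\gamma$ between times $\lceil m/50\rceil$ and $\lfloor m/25\rfloor$.

If no edge of $\tau$ lies in a face, then $\tau$ lies on $\gamma'$ before time $m/25+\ell$. It is then a path in $P\cap P'$ longer than $m/100$, which is impossible.

So some face $\Pi$, with relator $Q$, has an edge on $\tau$. If $\Pi$ is small, it cannot reach the third side. In either case (b) applies, so $Q$ contains a subpath of $\gamma$ through that edge of length greater than $\sigma(Q)/3$. This subpath overlaps $P$ in length at least $\min(\sigma(Q)/3,\ m/3-m/25)$. Hence $Q=P$.

By planarity, the first edges of $\Pi$ on $\gamma$ and on $\gamma'$ are joined in $\partial\Pi$ by interior edges and edges of the third side. Thus $\gamma'$ reaches $\Pi$ by time $m/25+m/8+2\ell<m/5$. By (b), it then remains in $P$ for more than $m/3$ steps. It lies in $P'$ until time $m/3$. So $P$ and $P'$ again share a path longer than $m/100$. This proves the claim.

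Treat $\{1\}$ as one more relator, with $Z_{\{1\}}=\{1\}$; the claim still holds. Let $Z$ be the union of all the sets $Z_P$.

*Points near $Z$.* If $d(x,Z)\le3L$, exactly one $Z_P$ is within $3L$ of $x$. Choose a geodesic of length at most $3L$ from $x$ to some $z\in P$, with label $w$. Put
$$T(x)=\{\overline{ww'}:w'\text{ labels a path in }P\text{ starting at }z\}\in\Omega.$$
Convexity of $P$ and (a) show that $T(x)$ is independent of the choices. They also show that $T(x)=sT(xs)$ whenever both sides are defined.

*Points far from $Z$.* If $d(x,Z)>L$, choose a geodesic $\gamma_x$ from $x$ to $1$. Let $y(x)\in\Gamma$ be spelled by its first $L$ letters, so $|y(x)|=L$.

Suppose that also $d(xs,Z)>L$, and fill the triangle with sides $\gamma_x$, $\gamma_{xs}$ and the edge from $x$ to $xs$. The $L$-th edge of $\gamma_x$ lies in no large face, since otherwise (b) would give a point of $Z$ within $L$ of $x$. It therefore lies on $\gamma_{xs}$ or in a small face meeting $\gamma_{xs}$. Hence $d(\gamma_x(L),\gamma_{xs}(L))\le2c+1$. By (a),
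$$d(y(x),s\,y(xs))\le2c+1\quad\text{in }\Gamma.$$

*Interpolation.* Let $\chi(x)$ equal $1$ for $d(x,Z)\le L+1$, equal $0$ for $d(x,Z)\ge2L+1$, and be affine in $d(x,Z)$ between these values. Put
$$\zeta_x=\chi(x)\delta_{T(x)}+(1-\chi(x))\theta(y(x)).$$
By (3.1), $\|\zeta_x-s\zeta_{xs}\|_1\le2/L+\varepsilon/2\le\varepsilon$. All trees involved meet a fixed finite subset of $\Gamma$, so they lie in a compact subset of $\Omega$. ∎

## 4. Representations along trees do not change K-theory

For a $\Gamma$-algebra $D$, put
$$\mathcal M=M\big((D\otimes C_0(\Omega))\rtimes_{\max}\Gamma\big).$$
This algebra contains $M(D)$, $C_b(\Omega)$ and the canonical unitaries $u_g$. Write $\|\cdot\|_{D,\Omega}$ for its norm.

**Theorem 4.1.** *Let $A\subset M(D)$ be a separable invariant C\*-subalgebra, and let $B$ be the closure of $A\rtimes_{\rm alg}\Gamma$ in $\mathcal M$. Then the identity on $A\rtimes_{\rm alg}\Gamma$ extends to a surjection $B\to A\rtimes_r\Gamma$ that is an isomorphism on $K$-theory.*

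We will contract the kernel by deforming along the trees. Such a deformation depends on $T\in\Omega$, whereas $B$ need contain no functions on $\Omega$. The key is Step 3: on the kernel, one matrix coefficient of the deformation is the multiplier $t^{|g|}$, which is independent of $T$.

*Proof.* **Step 1. The deformation.**

For $t\in[0,1]$, put $t'=\sqrt{1-t^2}$. We use the unitary representations $\pi_t$ of $F$ on $\ell^2F$ from [JV, PS]. For $s\in S^{\pm1}$ they are given by
$$\pi_t(s)\delta_1=t\delta_1+t'\delta_s,\qquad \pi_t(s)\delta_{s^{-1}}=t'\delta_1-t\delta_s,\qquad \pi_t(s)\delta_w=\delta_{sw}\ \text{ otherwise}.$$
They have the following properties.

- The representation $\pi_0$ is regular.
- We have $\pi_t(h)\delta_w=\delta_{hw}$ unless $w$ lies on the segment $[1,h^{-1}]$. So $\pi_t(h)-\pi_0(h)$ is a finite matrix, continuous in $t$.
- The representation $\pi_1$ fixes $\delta_1$. On the complement it is the representation on oriented edges, a multiple of $\pi_0$.

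Put $\xi_w=\pi_t(w)\delta_1$, and let $w^-$ be $w$ with its last letter removed. Then
$$\xi_w=t\xi_{w^-}+t'\delta_w\quad(w\ne1),\qquad \langle\xi_w,\xi_{w'}\rangle=t^{|w^{-1}w'|}. \tag{4.1}$$

Define $h(T,g)=w(p_T1,p_Tg)\in F$. It satisfies the cocycle identity
$$h(T,gg')=h(T,g)\,h(g^{-1}T,g').$$
For fixed $g$, it is locally constant in $T$ and takes finitely many values, by Lemma 3.3. Let $e_{g,h}\in C_b(\Omega)$ be the indicator of $\{T:h(T,g)=h\}$.

Represent $(D\otimes C_0(\Omega))\rtimes_{\max}\Gamma$ faithfully and nondegenerately on $\mathcal H$. The formulas
$$\Phi_t(a)=a\otimes1\quad(a\in D\otimes C_0(\Omega)),\qquad \Phi_t(u_g)=\sum_he_{g,h}u_g\otimes\pi_t(h)$$
define a nondegenerate covariant representation. Hence they define a representation $\Phi_t$ of $\mathcal M$ on $\mathcal H\otimes\ell^2F$.

For $v\in\Gamma$, let $Q_v$ be the diagonal projection whose $w$-th entry is the indicator of $\{T:(p_T1)\bar w=v\}$. These projections sum to $1$ and commute with $\Phi_0(A)$. They satisfy $\Phi_0(u_g)Q_v\Phi_0(u_g)^*=Q_{gv}$. So $\Phi_0|_B$ is a regular representation, and it is faithful on $A$. Therefore
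$$\|\Phi_0(b)\|=\|b\|_r\qquad(b\in A\rtimes_{\rm alg}\Gamma).$$
This gives the surjection. Its kernel is $J=B\cap\ker\Phi_0$, and we must prove that $K_*(J)=0$.

For algebraic $b$, the difference $\Phi_t(b)-\Phi_0(b)$ is a finite matrix over $\mathcal M$, continuous in $t$. By approximation, the maps $\Phi_t$ define a homomorphism
$$\Phi:J\to C\big([0,1],\mathcal M\otimes\mathcal K(\ell^2F)\big). \tag{4.2}$$

**Step 2. A vector that recovers the word metric.**

For $T\in\Omega$, put $o=p_T1$ and $W_T=\{w(o,v):v\in T\}$. This is a subtree of $F$ containing $1$. For $t<1$, with $0^0=1$, define
$$\eta_t(T)=t^{|o|}\delta_1+\sum_{w\in W_T\setminus\{1\}}\frac{t^{|o\bar w|}-t^{|o\overline{w^-}|+1}}{t'}\,\delta_w.$$
Put $\eta_1(T)=\delta_1$.

By Lemma 3.3, the terms with $|w|>\kappa$ vanish. Every coefficient in the sum lies in $[0,t^{|o|}t']$. If $1\in T$, then $\eta_t(T)=\delta_1$. Induction using (4.1) gives
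$$\langle\eta_t(T),\xi_w\rangle=t^{|o\bar w|}\qquad(w\in W_T). \tag{4.3}$$

We claim that, with $h=h(T,g)$,
$$\langle\pi_t(h)\eta_t(g^{-1}T),\eta_t(T)\rangle=t^{|g|}\quad\text{whenever }|h|\ge2\kappa. \tag{4.4}$$
We may assume $t<1$. By (4.1), we can write $\eta_t(g^{-1}T)=\sum\alpha_w\xi_w$, summing over $w\in W_{g^{-1}T}$ with $|w|\le\kappa$. Put $v_w=(p_Tg)\bar w\in T$.

Let $v$ be the point of $[p_T1,p_Tg]$ at distance $\kappa$ from $p_T1$. It lies on every segment $[p_T1,v_w]$. By (4.3) and Lemma 3.3, the left side of (4.4) is
$$\sum\alpha_wt^{d(1,v_w)}=t^{d(1,v)}\sum\alpha_wt^{d(v,v_w)}=t^{d(1,v)}t^{d(v,g)}=t^{|g|}.$$
The middle equality uses (4.1) and (4.3) for $g^{-1}T$. This proves (4.4).

Regard $\eta_t$ as a finite column over $C_b(\Omega)$, and hence as an operator $\mathcal H\to\mathcal H\otimes\ell^2F$. Let $\chi_n$ be the indicator of the compact open set $\{T:d(1,T)\le n\}$. For a constant $C$ independent of $t$ and $n$,
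$$\|\eta_t\|\le C,\qquad \|\eta_t(1-\chi_n)\|\le Ct^n. \tag{4.5}$$
For each $n$, the map $t\mapsto\eta_t\chi_n$ is norm continuous on $[0,1]$.

**Step 3. The matrix coefficient preserves $J$.**

Let $m_t(au_g)=t^{|g|}au_g$. Ozawa [Oz] proved that the kernels $t^{d(x,y)}$, for $0<t<1$, are uniformly bounded Schur multipliers on a hyperbolic group. So the maps $m_t$ are uniformly bounded on $A\rtimes_r\Gamma$.

Let $E_h(b)$ be the $(h,1)$ entry of $\Phi_0(b)$. Then $E_h(au_g)=e_{g,h}au_g$ and $\|E_h(b)\|\le\|b\|_r$. By (4.4), for algebraic $b$,
$$m_t(b)=\eta_t^*\Phi_t(b)\eta_t+\sum_{|h|<2\kappa}\Big(E_h(m_tb)-\eta_t^*\big(E_h(b)\otimes\pi_t(h)\big)\eta_t\Big).$$
The finite sum has norm at most $C'\|b\|_r$, uniformly in $t$.

Consequently, the $m_t$ extend to uniformly bounded maps $B\to B$. They preserve $J$ and converge pointwise to the identity as $t\to1$. On $J$ the finite sum vanishes, so
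$$\eta_t^*\Phi_t(j)\eta_t=m_t(j)\in J\qquad(j\in J,\ 0\le t\le1). \tag{4.6}$$

For $t<1$, equations (4.5) and (4.6) give $\|m_t(j)(1-\chi_n)\|\to0$ as $n\to\infty$. Since $m_t(j)\to j$,
$$\|j(1-\chi_n)\|\to0\qquad(j\in J). \tag{4.7}$$
Now $\Phi_t(j)\eta_t(1-\chi_n)=\Phi_t(j(1-\chi_n))\eta_t$. So $t\mapsto\Phi_t(j)\eta_t$ is the uniform limit of the continuous functions $t\mapsto\Phi_t(j)\eta_t\chi_n$, and is itself norm continuous.

Put $\mathcal N=C([0,1],\mathcal M)$, and let $\mathcal X=\ell^2F\otimes\mathcal N$ be the standard Hilbert module. Define
$$\mathcal Y=\overline{\operatorname{span}}\ \Phi(J)\,\eta\,C([0,1],B+\mathbb C1)\subset\mathcal X.$$
By (4.6), $\mathcal Y$ is a Hilbert module over $C([0,1],J)$, and $J$ acts on it through $\Phi$. Its fibre at $0$ is zero. Its fibre at $1$ is $J$, with the left multiplication action.

**Step 4. The algebra $J$ acts on $\mathcal Y$ by compact operators.**

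Let $\mathcal Y'=\overline{\operatorname{span}}\,\mathcal Y\mathcal N$. We first show that each column $\Phi(j)(1\otimes\delta_w)$ lies in $\mathcal Y'$. By partitions of unity, it suffices to check this at each $t$.

At $t=1$, the decomposition of $\pi_1$ gives $\Phi_1(j)=\Phi_1(j)\eta_1\eta_1^*$, which is enough.

Let $t<1$, and let $\omega_w$ be the indicator of $\{T:w\in W_T\}$. The tree $W_{g^{-1}T}$ contains the segment $[1,h(T,g)^{-1}]$. So $\Phi_t(u_g)$ and $\Phi_0(u_g)$ agree on $(1-\omega_w)\otimes\delta_w$. It follows that $\Phi_t(j)$ annihilates this column. By (4.7),
$$\Phi_t(j)(1\otimes\delta_w)=\lim_n\Phi_t(j)(\chi_n\omega_w\otimes\delta_w).$$

The function $\chi_n\omega_w$ is a finite sum of indicators of sets $O=\{T:p_T1=o,\ w\in W_T\}$. Let $w'$ be a prefix of $w$, and put $g=o\overline{w'}$. For $T\in O$, we have $g\in T$, $h(T,g)=w'$ and $\eta_t(g^{-1}T)=\delta_1$. Therefore
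$$\Phi_t(u_g)\,\eta_t\,u_g^*1_O=1_O\otimes\xi_{w'}.$$
By (4.1), $1_O\otimes\delta_w$ is a linear combination of these columns. Since $Ju_g=J$, the assertion follows.

Identify $\mathcal K(\mathcal Y)$ with $\overline{\operatorname{span}}\,\mathcal Y\mathcal Y^*\subset\mathcal K(\mathcal X)$, and let $(e_\lambda)$ be an approximate unit for it. It converges pointwise to the identity on $\mathcal Y'$. By (4.2), $\Phi(j^*)$ is compact on $\mathcal X$, and its columns lie in $\mathcal Y'$. So $e_\lambda\Phi(j^*)\to\Phi(j^*)$ in norm. Taking adjoints,
$$\Phi(j)=\lim_\lambda\Phi(j)e_\lambda\in\mathcal K(\mathcal Y).$$

Thus $(\mathcal Y,\Phi,0)$ is a Kasparov homotopy from $0$ to the identity of $J$. Hence $K_*(J)=0$. ∎

## 5. Proof of Theorem B

For a $G$-algebra $A$, put $D_A=A\otimes\ell^\infty(G)$. The group $\Gamma$ acts on it through the quotient $\Gamma\to G$. Write $\bar b$ for the image of $b\in A\rtimes_{\rm alg}\Gamma$ in $A\rtimes_{\rm alg}G$.

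**Lemma 5.1.** *Let $G$ and $\varepsilon$ be as in Proposition 3.4. For $b=\sum b_gu_g\in A\rtimes_{\rm alg}\Gamma$,*
$$\|\bar b\|_{\mathcal E}\le\|b\|_{D_A,\Omega}+\varepsilon\sum_g|g|\,\|b_g\|.$$

*Proof.* Let $X=\ell^\infty(G,\ell^2\Omega)$, using counting measure on $\Omega$. This is an equivariant Hilbert $\ell^\infty(G)$-module for the action $(g\xi)(x)=g\,\xi(g^{-1}x)$ of $\Gamma$. The algebra $C_0(\Omega)$ acts on it by multiplication. The vector $\xi(x)=\zeta_{x^{-1}}^{1/2}$ satisfies
$$\langle\xi,\xi\rangle=1,\qquad\|1-\langle\xi,g\xi\rangle\|\le\varepsilon|g|.$$

Represent $D_A\rtimes_{\max}G$ faithfully and nondegenerately on $\mathcal H$. Then $X\otimes_{\ell^\infty(G)}\mathcal H$ carries a covariant representation of $(D_A\otimes C_0(\Omega),\Gamma)$. The isometry $W\eta=\xi\otimes\eta$ maps into its essential subspace, because the $\zeta_x$ have a common compact support. Hence
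$$W^*bW=\sum_g\langle\xi,g\xi\rangle b_gu_g$$
has norm at most $\|b\|_{D_A,\Omega}$. By Theorem A, the norm of $\bar b$ on $\mathcal H$ is $\|\bar b\|_{\mathcal E}$. The inequality follows. ∎

Call $u$ *almost unitary* if $\|u^*u-1\|\le\frac12$ and $\|uu^*-1\|\le\frac12$. Such an element is invertible.

**Lemma 5.2.** *There is a number $f=f(\Theta_1,\dots,\Theta_k)$ with the following property. Let $G$ be defined by a family extending $\Theta_1,\dots,\Theta_k$, satisfying (SC), with $\sigma_n\ge f$ for $n>k$. Let $A$ be a separable $G$-algebra. Suppose that $b\in A\rtimes_{\rm alg}\Gamma$ is supported in the ball of radius $k$, and that $1+b$ is almost unitary in $(D_A\rtimes_{\max}\Gamma)^+$. Then*
$$[1+\bar b]\in K_1(A\rtimes_{\mathcal E}G)$$
*lies in the image of $\mathrm{as}_{\mathcal E}$.*

*Proof.* Otherwise there are counterexamples $(G^i,A_i,b_i)$ in which the least girth of the added graphs tends to infinity.

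We have $\|b_i\|\le3$, so the coefficients of the $b_i$ define finitely many elements of $\prod A_i$. Let $A$ be the separable $\Gamma$-invariant algebra that they generate. Then $b=(b_i)\in A\rtimes_{\rm alg}\Gamma$.

Put $D_i=A_i\otimes\ell^\infty(G^i)$ and $D=\bigoplus D_i$. Let $B$ be the completion in Theorem 4.1 for $A\subset M(D)$. Its norm is
$$\|a\|_B=\sup_i\|a_i\|_{D_i,\Omega}\le\sup_i\|a_i\|_{D_i\rtimes_{\max}\Gamma}.$$
So $1+b$ is almost unitary in $B^+$. By Theorem 4.1 and Lafforgue's theorem, its class in $K_1(B)$ is the image of $\mathrm{as}_{\max}(z)$ for some $z\in K_1^{\rm top}(\Gamma;A)$.

Put $B_i=A_i\rtimes_{\mathcal E}G^i$. Lemma 5.1 gives $\limsup_i\|\bar a_i\|_{\mathcal E}\le\|a\|_B$ for algebraic $a$. Hence the composite
$$A\rtimes_{\max}\Gamma\to\prod B_i\to\prod B_i\Big/\bigoplus B_i$$
factors through $B$.

The class $[(1+\bar b_i)_i]$ and the image of $\mathrm{as}_{\max}(z)$ in $K_1(\prod B_i)$ therefore differ by a class coming from $\bigoplus K_1(B_i)$. Their $i$-th coordinates agree for large $i$. By naturality in the coefficients and (K2), $[1+\bar b_i]$ then lies in the image of $\mathrm{as}_{\mathcal E}$ for $G^i$. This is a contradiction. ∎

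*Proof of Theorem B.* Take $f$ from Lemma 5.2. Let $G_k$ be the group defined by the first $k$ graphs, and let $A$ be a separable $G$-algebra. Let $B_k$ be the closure of $A\rtimes_{\rm alg}G_k$ in $D_A\rtimes_{\max}G_k$.

The universal property gives $D_A\rtimes_{\max}G=\varinjlim D_A\rtimes_{\max}G_k$. By Theorem A,
$$A\rtimes_{\mathcal E}G=\varinjlim B_k. \tag{5.1}$$

*Injectivity.* Suppose that $\mathrm{as}_{\mathcal E}(z)=0$. By (K2) and (5.1), for large $k$ the class $z$ comes from some $z_k\in K_*^{\rm top}(G_k;A)$ whose image in $K_*(B_k)$ is zero. Since $B_k$ maps onto $A\rtimes_rG_k$, we get $\mathrm{as}_r(z_k)=0$. By (K1), $z_k=0$.

*Surjectivity.* By suspension, it suffices to treat $K_1$. After replacing $A$ by a matrix algebra over it, a given class has a representative $1+\bar b$, where $\bar b$ is algebraic and both unitary defects are less than $\frac12$.

Lift $\bar b$ to $A\rtimes_{\rm alg}F$. By (5.1), its image in $A\rtimes_{\rm alg}G_k$ satisfies the hypotheses on $b$ in Lemma 5.2 for all large $k$. By sparsity, the girth hypothesis also holds for one of these $k$. So the class lies in the image of $\mathrm{as}_{\mathcal E}$.

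Thus $G$ satisfies BGW. The remaining assertions follow from Lemma 2.1. ∎

*Proof of Corollary C.* Take bounded-degree expanders whose girths tend to infinity and whose diameter-to-girth ratios are bounded. By [Os, Theorem 2.7], a subsequence has a labelling over a finite alphabet satisfying (SC). Pass to a sparse subsequence. The resulting group contains these expanders isometrically, so the classical conjecture with coefficients fails for it [HLS, Os]. It satisfies BGW by Theorem B.

The group of [O1] is $H=V\rtimes G$, where $V$ is a countable vector space over a finite field. The group $G$ is defined by expanders carrying Osajda's labelling, with small cancellation parameter less than $1/100$. The conditions imposed on these graphs in [O1, §3] are preserved under passage to subsequences; this freedom is also used in [AF]. We may therefore start with a sparse sequence, and then $H$ satisfies BGW.

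By [O1, Theorem 1.1], $\mathrm{as}_r$ is not surjective onto $K_0(C^*_r(H))$. It is the composite of the bijection $\mathrm{as}_{\mathcal E}$ with $K_0(C^*_{\mathcal E}(H))\to K_0(C^*_r(H))$. The latter map is therefore not surjective. ∎
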